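\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}{Corollary}[MainThm]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Higher isoperimetric inequalities for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in a finitely generated nilpotent group of class $c$, or a simply connected nilpotent Lie group of class $c$, all $k$-spheres and $k$-cycles of volume $n$ have fillings of volume $O(n^{c+1/k})$. The case $k=1$ is the $c+1$-theorem of Gersten, Holt and Riley. For $2$-cycles and $c\ge 10$ we show that the exponent cannot be lowered below $c$.

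\medskip
\noindent{\footnotesize\textbf{2020 Mathematics Subject Classification:} 20F65, 20F18, 53C23\\
\emph{Key words and phrases:} nilpotent group, higher Dehn function, filling volume}
\end{abstract}

\section{Introduction}

Our main result extends to all dimensions the theorem of Gersten, Holt and Riley \cite{GHR} that loops of length $n$ in a nilpotent group of class $c$ bound discs of area $O(n^{c+1})$.

\begin{MainThm}\label{A}
If $\Gamma$ is a finitely generated nilpotent group of class $c$, then for every $k\ge1$
$$\delta^k_\Gamma(n)\preceq n^{c+1/k}\qquad\text{and}\qquad \FV^{k+1}_\Gamma(n)\preceq n^{c+1/k}.$$
\end{MainThm}

Here $\delta^k$ measures the volume needed to fill $k$-spheres by balls, and $\FV^{k+1}$ the volume needed to fill integral $k$-cycles by chains; see \S2. In particular $\delta^1$ is the usual Dehn function.

We deduce Theorem~\ref{A} from a more precise statement about Lie groups. Let $G$ be a simply connected nilpotent Lie group of class $c$ and dimension $m$, with a left-invariant Riemannian metric. Let $\g=\g_1\supset\g_2\supset\cdots$ be the lower central series of its Lie algebra. Form the list $\nu_1\le\dots\le\nu_m$ in which $j$ occurs $\dim\g_j/\g_{j+1}$ times. For $1\le k<m$ put
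$$w_k=\nu_1+\dots+\nu_k,\qquad W_k=\nu_{m-k+1}+\dots+\nu_m,\qquad \alpha_k=\frac{1+W_k}{w_k}.$$
Since $w_k\ge k$ and $W_k\le kc$, we have $\alpha_k\le c+1/k$.

\begin{MainThm}\label{B}
For $G$ as above and $1\le k<m$ there is a constant $C$ with the following property. Let $M$ be a finite complex of dimension at most $k$, let $n\ge1$, and let $f:M\to G$ be a Lipschitz map of $k$-volume at most $n$. Then $f$ has a Lipschitz null-homotopy of $(k+1)$-volume at most $Cn^{\alpha_k}$.

The null-homotopy has two stages. The first moves each point along a path of length at most $Cn^{1/w_k}$ and ends at a map that factors through a complex of dimension at most $k-1$. The second has volume zero.
\end{MainThm}

For a loop, the first stage already ends at a constant map. So we obtain a new proof of the $c+1$-theorem, with discs of linear diameter.

The proof does not use induction on the class. We rescale $G$ until $f$ has tiny volume. This changes the group law, but only within a compact family. In the rescaled group we move $f$ a bounded distance to a map of rank less than $k$, along paths tangent to the first layer of $\g$. When the scaling by $s$ is undone, the direction of motion is stretched by $s$, and the other $k$ directions together by at most $s^{W_k}$.

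\begin{MainCor}\label{lie}
For every simply connected nilpotent Lie group $G$, with or without a lattice, and for $1\le k<\dim G$, the functions $\delta^k_G$ and $\FV^{k+1}_G$ are $\preceq n^{\alpha_k}$.
\end{MainCor}

We compare these results with earlier work. Pittet \cite{Pittet} proved the bound $n^{c+1}$ for loops in Carnot (that is, graded) groups, and \cite{GHR} removed the grading hypothesis. For cycles of higher dimension in Carnot groups, Wenger \cite{Wenger} obtained the exponent $c+1/(1+c+\dots+c^{k-1})$. For $c,k\ge2$ this is a little smaller than $c+1/k$, but the proof needs dilating automorphisms. Exact exponents are known in the top dimension \cite{CSC} and for special Carnot groups \cite{Young,Gruber}.

For general nilpotent groups, polynomial bounds in all dimensions were asserted by Gromov \cite{Gromov} and proved by Riley \cite{Riley} for spheres and by Pallier \cite{Pallier} for cycles; see also \cite{SW}. The exponents given by Pallier's proof grow with $k$, and the proof requires a lattice. He expected the growth to be an artefact, and he asked for a version without lattices. Corollary~\ref{lie} removes the lattice hypothesis and gives a general bound that decreases with $k$. The family of rescaled group laws goes back to Pansu \cite{Pansu}, and its use for filling problems was proposed by Gromov \cite[5.A$_5$]{Gromov}. Federer--Fleming approximation at large scales was used for Carnot groups by Young \cite{Young}.

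For $k=1$, free nilpotent groups show that Theorem~\ref{A} is optimal \cite{BMS}. For $k\ge2$, the largest exponent in class $c$ that we have found in the literature is $1+c/k$, attained by jet groups \cite{Young}. One might therefore guess that $1+c/k$ is the correct generalisation of $c+1$. It is not.

\begin{MainThm}\label{C}
For every $c\ge10$ there is a finitely generated torsion-free nilpotent group $\Gamma$ of class $c$ with
$$\FV^3_\Gamma(n)\succeq (n/\log n)^c.$$
\end{MainThm}

So for $c\geq 10$ the best general exponent for $2$-cycles lies between $c$ and $c+\frac12$. We do not determine it exactly. For spheres of dimension $k\ge2$ and cycles of dimension $k\ge3$, we do not know how close $c+1/k$ is to optimal.

\section{Higher Dehn functions and filling volume functions}

A \emph{complex} is a $\Delta$-complex, and a continuous map from a finite complex is \emph{Lipschitz} if it is Lipschitz on each simplex. The $k$-volume $\Vol_k(f)$ is the sum, over the $k$-simplices, of the integral of the $k$-dimensional Jacobian $J_kf$. The \emph{mass} of an integral Lipschitz singular $k$-chain $\sum n_i\sigma_i$ is $\sum|n_i|\Vol_k(\sigma_i)$.

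\begin{defn}
Let $G$ be as in \S1. Then $\delta^k_G(n)$ is the supremum, over Lipschitz maps $S^k\to G$ of volume at most $n$, of the infimal volume of a Lipschitz extension to the ball. Likewise $\FV^{k+1}_G(n)$ is the supremum, over integral Lipschitz $k$-cycles $T$ of mass at most $n$, of the infimal mass of an integral Lipschitz chain with boundary $T$.
\end{defn}

Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. A finitely generated nilpotent group $\Gamma$ of class $c$ has a subgroup of finite index that is a cocompact lattice in a simply connected nilpotent Lie group $G$ of class at most $c$. The combinatorial functions of $\Gamma$ then satisfy
$$\delta^k_\Gamma\simeq\delta^k_G\qquad\text{and}\qquad\FV^{k+1}_\Gamma\simeq\FV^{k+1}_G.$$
This is a standard consequence of the deformation theorem \cite[Theorem~10.3.3]{Epstein}; see \cite{ABDY,Young}. We therefore work in Lie groups throughout.

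\begin{lemma}
Theorem~\ref{B} implies Corollary~\ref{lie} and Theorem~\ref{A}.
\end{lemma}

\begin{proof}
A null-homotopy of a sphere gives a ball of the same volume. Given a cycle $T=\sum n_i\sigma_i$, take $|n_i|$ simplices for each $\sigma_i$, and identify those proper faces that are equal as singular simplices. This yields $f:M\to G$, with $\Vol_k(f)$ equal to the mass of $T$, and a cycle in $M$ that maps to $T$. Applying the prism operator to the null-homotopy, and adding a constant chain if necessary, gives a filling of $T$ of the required mass. For $k\ge\dim G$ all $(k+1)$-volumes vanish, so Theorem~\ref{A} holds in that range as well.
\end{proof}

\section{Proof of Theorem~\ref{B}}

Choose subspaces with $\g_j=V_j\oplus\g_{j+1}$. Any two left-invariant metrics are bi-Lipschitz equivalent, so we may assume that the $V_j$ are orthogonal. For $s\ge1$ let $D_s$ be the linear map that multiplies $V_j$ by $s^j$. Put $\eps=1/s$ and
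$$[X,Y]_\eps=D_s^{-1}[D_sX,D_sY].$$
Since $[V_i,V_j]\subset\g_{i+j}$, this bracket is polynomial in $\eps$. It is therefore defined for all $\eps\in[0,1]$, and it satisfies $[\g_i,\g_j]_\eps\subset\g_{i+j}$.

Let $G_\eps$ be the space $\g$ with the corresponding Baker--Campbell--Hausdorff product, and with the left-invariant metric $d_\eps$ given by the fixed inner product. We identify $G$ with $G_1$. The map $D_s:G_{1/s}\to G$ is a group isomorphism, and its derivative in left-invariant frames is $D_s$. For $\xi\in\Lambda^k\g$ and $Y\in V_1$ we have
\begin{equation}\label{scale}
|D_s^{-1}\xi|\le s^{-w_k}|\xi|,\qquad |D_s(Y\wedge\xi)|\le s^{1+W_k}|Y|\,|\xi|.
\end{equation}

In this section, \emph{uniform} means independent of $\eps\in[0,1]$, of $M$ and of $f$, and $C$ denotes a uniform constant that may change from line to line. For fixed $R$, the $d_\eps$-balls of radius $R$ about the identity lie in one compact subset of $\g$. Indeed, a path is recovered from its velocity in the left-invariant frame by integrating one layer at a time, with coefficients polynomial in $\eps$ and in the earlier layers. On compact sets the metrics are uniformly comparable to the Euclidean one. It follows that balls of a fixed radius have volumes uniformly bounded above and below.

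We prepare for the proof with two lemmas and a proposition. Call a path \emph{horizontal} if its velocity in the left-invariant frame lies in $V_1$.

\begin{lemma}\label{paths}
There are horizontal paths $t\mapsto P_\eps(g,t)$, $0\le t\le1$, from the identity to $g$ in $G_\eps$, such that $P_\eps(g,t)$ is polynomial in $(\eps,g,t)$ on each interval of a fixed finite partition of $0\le t\le1$.
\end{lemma}

\begin{proof}
Choose a basis $X_1,\dots,X_m$ of $\g$ in which $X_i$ is the $V_{\nu_i}$-component of an iterated bracket $[Y_{i1},[Y_{i2},\dots,Y_{i\nu_i}]]$ of elements of $V_1$. Let $\gamma_i(t)$ be the corresponding iterated group commutator of $tY_{i1},Y_{i2},\dots,Y_{i\nu_i}$ in $G_\eps$. It is polynomial in $(\eps,t)$, and it equals $tX_i$ modulo $\g_{\nu_i+1}$. So the $V_j$-component of $g=\gamma_1(t_1)\cdots\gamma_m(t_m)$ is $\sum_{\nu_i=j}t_iX_i$ plus a polynomial in $\eps$ and the $t_i$ with $\nu_i<j$.

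Solving this triangular system expresses the $t_i$ as polynomials in $(\eps,g)$. On expanding the commutators, $g$ becomes a product of a fixed number of elements of $V_1$, each polynomial in $(\eps,g)$. Follow the corresponding segments of one-parameter subgroups in turn.
\end{proof}

For maps $f_0,f_1$ defined on $M$, we write $\Vol_k(f_0,f_1)$ for the volume of the map $(f_0,f_1)$ into the product of the targets.

\begin{lemma}\label{homotopy}
Fix $R>0$, and let $\eps=1/s$. Suppose that $f_0,f_1:M\to G_\eps$ are Lipschitz and $d_\eps(f_0,f_1)\le R$ everywhere. Then $D_sf_0$ and $D_sf_1$ are joined in $G$ by a Lipschitz homotopy of volume at most $Cs^{1+W_k}\Vol_k(f_0,f_1)$, whose tracks have length at most $Cs$.
\end{lemma}

\begin{proof}
The map $Q(g,h,t)=gP_\eps(g^{-1}h,t)$ commutes with left translations. By compactness, its derivative is uniformly bounded on the set where $d_\eps(g,h)\le R$. Put $H(z,t)=Q(f_0(z),f_1(z),t)$. In the left-invariant frame, $\partial_tH$ is a uniformly bounded element of $V_1$, and the wedge of the $k$ derivatives along $M$ has norm at most $CJ_k(f_0,f_1)$. By \eqref{scale}, the homotopy $D_sH$ has the stated properties.
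\end{proof}

The next result is a form of the Federer--Fleming deformation theorem. What matters is that it controls the joint volume of the old and new maps.

\begin{prop}\label{deform}
There is a uniform $v_0>0$ with the following property. For each Lipschitz map $f:M\to G_\eps$ with $\Vol_k(f)\le v_0$, there is a map $f':M\to G_\eps$ that factors, by Lipschitz maps, through a finite complex of dimension at most $k-1$, and satisfies
$$d_\eps(f,f')\le C,\qquad \Vol_k(f,f')\le C\Vol_k(f).$$
\end{prop}

\begin{proof}
Let $\mathcal N$ be a maximal $1$-separated subset of $G_\eps$. Let $K\subset\ell^2(\mathcal N)$ be the simplicial complex whose simplices are the subsets of diameter at most $4$. By the volume bounds for balls, $K$ has uniformly bounded valence and dimension. Normalising the functions $\max\{0,2-d_\eps(\cdot,p)\}$, $p\in\mathcal N$, to have sum $1$ gives a uniformly Lipschitz map $\varphi:G_\eps\to K$.

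Order $\mathcal N$, and define $\psi:K\to G_\eps$ by induction over skeleta. Put $\psi(p)=p$ on vertices. If $p$ is the first vertex of a simplex and $z$ lies in the opposite face, put
$$\psi((1-t)p+tz)=p\cdot\big(t\,(p^{-1}\psi(z))\big),$$
using scalar multiplication in $\g$. Then $\psi$ is uniformly Lipschitz on each simplex.

Start with $g=\varphi f$, so that $\Vol_k(f,g)\le C\Vol_k(f)$. Suppose that $g$ satisfies such a bound and has image in the $d$-skeleton, where $d\ge k$. We push it into the $(d-1)$-skeleton.

Let $\Delta$ be a $d$-simplex, let $\Delta'$ be the concentric simplex of half the size, and put $M_\Delta=g^{-1}(\operatorname{int}\Delta)$. For $a\in\Delta'$, let $\rho_a$ be radial projection from $a$ to $\partial\Delta$. Its derivative at $z$ has rank at most $d-1$ and norm at most $C/|z-a|$. Hence, almost everywhere on $M_\Delta$,
$$J_k(f,\rho_ag)\le C\,|g-a|^{-(d-1)}J_k(f,g).$$
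The integral of $|z-a|^{-(d-1)}$ over $a\in\Delta'$ is bounded independently of $z\in\Delta$. So for $a$ in at least two thirds of $\Delta'$, by measure,
$$\int_{M_\Delta}J_k(f,\rho_ag)\le C\int_{M_\Delta}J_k(f,g).$$
If $d>k$, then $g(M)$ has $d$-dimensional measure zero. If $d=k$, its measure is at most $Cv_0$, which is less than a third of that of $\Delta'$ when $v_0$ is small. In either case we can choose such an $a$ outside $g(M)$.

Apply these projections in the finitely many $d$-simplices whose interiors meet $g(M)$. The new map is Lipschitz, because the compact set $g(M)$ misses the centres. Outside the sets $M_\Delta$ it agrees with $g$, so its derivative there is unchanged almost everywhere. Thus $\Vol_k(f,g)$ grows by at most a uniform factor.

After a uniformly bounded number of steps, $g$ maps into the $(k-1)$-skeleton. Each $g(z)$ still lies in the smallest closed simplex containing $\varphi f(z)$. Therefore $f'=\psi g$ has the required properties.
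\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume $v_0\le1$. Put $s=(n/v_0)^{1/w_k}$ and $f_0=D_s^{-1}f:M\to G_{1/s}$. By \eqref{scale}, $\Vol_k(f_0)\le v_0$. Let $f_1$ be the map that Proposition~\ref{deform} provides for $f_0$. Lemma~\ref{homotopy} gives a homotopy from $f$ to $D_sf_1$ of volume at most $Cs^{1+W_k}\le Cn^{\alpha_k}$, with tracks of length at most $Cs\le Cn^{1/w_k}$. This is the first stage.

The derivative of $D_sf_1$ has rank at most $k-1$ almost everywhere. So the linear contraction $(z,t)\mapsto(1-t)D_sf_1(z)$ has rank at most $k$ almost everywhere, and its $(k+1)$-volume is zero.
\end{proof}

\section{Proof of Theorem~\ref{C}}

For each power $r\geq 2$ of $2$ we construct a $2$-cycle of area $O(r^2\log r)$, such that a closed left-invariant $3$-form has integral comparable to $r^{2c}$ over every filling. Using invariant forms for lower bounds is standard; see \cite{Burillo}.

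The group consists of matrices over a finite-dimensional algebra. The choice of algebra was suggested by the failure of the Poincar\'e lemma at singularities that are not quasi-homogeneous \cite{Reiffen}. The $3$-form comes from an isotropic ideal, as in Bordemann's theory of $T^*$-extensions \cite{Bordemann}. The word calculations are quantitative versions of familiar ones with Steinberg relations and elementary commutators; compare \cite{Milnor,VZ}.

\subsection*{The group and the form}

Fix $c\ge10$, and put $q=c(c-1)$ and $S=\R[\tau]/(\tau^{2q+c})$. Let $a\mapsto\bar a$ be the homomorphism $\Z[x,y]\to S$ with $\bar x=\tau^{c-1}$ and $\bar y=\tau^c$. Let $\fm$ be the real span of the images of the non-constant monomials. The monomials of degree $d$ map to the $\tau^j$ with $d(c-1)\le j\le dc$. Hence $\fm^c=\tau^qS$ and $\fm^{c+1}=\tau^{q+c-1}S$. Put
$$b_1=\tau,\qquad b_2=\tau^2,\qquad b_3=\tau^3-\tau^{c-3},\qquad b_4=\tau^4-\tau^{c-2},$$
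$$\fa=\operatorname{span}\{\tau^qb_1,\dots,\tau^qb_4\}+\fm^{c+1}.$$
Then $\fa$ is an ideal of $\fm$, and $\fa\subset\tau^{q+1}S$.

Let $\lambda:S\to\R$ be the sum of the coefficients of $\tau^{2q+5}$ and $\tau^{2q+c-1}$. We have $\fa\,\fm^{c+1}=0$, and modulo $\tau^c$ each product $b_ib_j$ is one of
$$\tau^2,\quad\tau^3,\quad\tau^4,\quad\tau^4-\tau^{c-2},\quad\tau^5-\tau^{c-1},\quad\tau^6,\quad\tau^7,\quad\tau^8.$$
As $c\ge10$, it follows that $\lambda(\fa^2)=0$.

Let $\hat\g=M_5(\fm)$ and $\fn=M_5(\fa)$, and define
$$\hat G=1+\hat\g,\qquad N=1+\fn,\qquad \pi:\hat G\to G=\hat G/N.$$
The group $G$ is simply connected and nilpotent of class at most $c$. An off-diagonal matrix unit times $\tau^q=\bar x^c$ is a bracket of $c$ elements and is not in $\fn$, so the class is exactly $c$. The Lie algebra of $G$ is defined over $\mathbb Q$, so $G$ has a cocompact lattice $\Gamma$, which is torsion-free of class $c$.

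The symmetric form $B(A,A')=\lambda(\tr AA')$ on $\hat\g$ vanishes on $\fn\times\fn$, and $\beta(A,A',A'')=B([A,A'],A'')$ is alternating. Call a matrix \emph{low} if its entries are polynomials in $\tau$ of degree at most $2c$. Choose a linear projection $p:\hat\g\to\fn$ that kills the low matrices. Define alternating $2$-forms on $\hat\g$ by
\begin{align*}
\omega_0(U\tau^i,U'\tau^j)&=\frac{j-i}{i+j}\,B(U\tau^i,U'\tau^j)\qquad(U,U'\in M_5(\R)),\\
\omega_1(A,A')&=B(pA,A')-B(A,pA').
\end{align*}
Regard $\omega=\omega_0+\omega_1$ as a left-invariant form on $\hat G$.

\begin{lemma}\label{form}
There is a closed left-invariant $3$-form $\eta$ on $G$ with $d\omega=\pi^*\eta$. The form $\omega$ equals $\omega_0$ on $\fn\times\fn$. It vanishes on $\fn\times M_5(\fm^{c+1})$ and on pairs of low matrices.
\end{lemma}

\begin{proof}
For an invariant $2$-form $\theta$, the value $d\theta(A,A',A'')$ is minus the cyclic sum of $\theta([A,A'],A'')$. The cyclic sum of $(l-i-j)/(i+j+l)$ is $-1$, so $d\omega_0=\beta$.

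If $A\in\fn$, then $\omega_1(A,\cdot)=B(A,\cdot)$. Since $\fn$ is an ideal, it follows that
$$d\omega_1(A,A',A'')=(-1+1-1)\,\beta(A,A',A'')\qquad(A\in\fn).$$
So $d\omega$ vanishes whenever an argument lies in $\fn$, and it descends to $G$. The other assertions follow from $B(\fn,\fn)=0$, the choice of $p$, and comparison of degrees in $\tau$.
\end{proof}

\subsection*{Cycles from words}

We write $[g,h]=ghg^{-1}h^{-1}$ and ${}^gh=ghg^{-1}$. Let $\Phi$ be the free group on the letters $e_{ij}(x)$ and $e_{ij}(y)$, where $i\ne j$ lie in $\{1,\dots,5\}$. From now on $k$ is also such an index. Send $e_{ij}(v)$ to the elementary matrix in $\hat G$ with $(i,j)$-entry $\bar v$. A word then defines a path from the identity, made of segments of one-parameter subgroups.

We use the following \emph{relators}, in which $u,v,u',v'\in\{x,y\}$:
\begin{align}
&[e_{ij}(u),e_{kl}(v)]&&(j\ne k,\ i\ne l),\label{R1}\\
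&[e_{ij}(u),e_{jk}(v)]\,[e_{il}(u'),e_{lk}(v')]^{-1}&&(i,j,k,l\text{ distinct},\ uv=u'v').\label{R2}
\end{align}
Each defines a loop in a connected abelian or Heisenberg subgroup of $\hat G$ whose Lie algebra consists of low matrices. Fix a Lipschitz disc filling each loop in that subgroup. By Lemma~\ref{form}, $\omega$ vanishes on all left translates of these discs.

\begin{lemma}\label{charge}
Let $\kappa_h,\kappa_h'\in\Phi$ represent $1+A_h,\,1+A_h'\in N$. Suppose that $\prod_h[\kappa_h,\kappa_h']$ is a product of $n$ conjugates of relators and their inverses. Then $G$ contains an integral $2$-cycle of mass $O(n)$, every filling of which has mass at least a fixed positive multiple of $|\sum_h\omega_0(A_h,A_h')|$.
\end{lemma}

\begin{proof}
The loop $\gamma$ defined by $\prod_h[\kappa_h,\kappa_h']$ bounds a signed sum $\hat T$ of $n$ translates of the chosen discs. Each $\kappa_h$ and $\kappa'_h$ projects to a loop at the identity of $G$, which $\pi\gamma$ traverses once in each direction. So $T=\pi\hat T$ is a cycle, of mass $O(n)$.

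Choose $\zeta$ with $d\zeta=\eta$, and put $\Omega=\omega-\pi^*\zeta$. This form is closed and is invariant under left translation by $N$. If $\partial U=T$, then
$$\int_U\eta=\int_T\zeta=-\int_{\hat T}\Omega.$$
As $\hat G$ is contractible, the last integral depends only on $\gamma$.

Replace each path $\kappa_h$ or $\kappa_h'$ by the straight segment in $N$ with the same endpoints. This does not change the integral. Indeed, a $2$-chain between the path and the segment occurs twice, with opposite signs, at positions that differ by a translation in $N$.

The new loop lies in $N$, and we fill it there. The form $\pi^*\zeta$ vanishes on $N$. Since $\fn^2\subset M_5(\fm^{c+1})$, Lemma~\ref{form} shows that $\omega|_N$ is the pull-back of the constant form $\omega_0$ under the homomorphism $N\to\fn/\fn^2$, $1+A\mapsto A$. The loop maps to the boundaries of the parallelograms spanned by the pairs $A_h,A_h'$. Hence $\int_{\hat T}\Omega=\sum_h\omega_0(A_h,A_h')$. The lemma follows because $\eta$ is bounded.
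\end{proof}

\subsection*{Steinberg relations at quadratic cost}

Let $r=2^\ell$ with $\ell\ge1$. A \emph{term} of degree $d\ge1$ is an element $\pm2^h\mu$ of $\Z[x,y]$, where $\mu$ is a monomial of degree $d$ and $0\le h\le d\ell$. Products of terms are terms, and any factorisation of $\mu$ into non-constant monomials extends to a factorisation into terms.

For each term $a$ we define a word $E_{ij}(a)$. In degree $1$, put $E_{ij}(tv)=e_{ij}(v)^t$. In higher degree, choose a factorisation $a=a_1a_2$ and an index $l\ne i,j$, and put $E_{ij}(a)=[E_{il}(a_1),E_{lj}(a_2)]$.

Write $w\approx w'$ if $w^{-1}w'$ is a product of $O(r^2)$ conjugates of relators and their inverses. Implied constants may depend on $c$ and on the degrees involved, but never on $r$. All degrees will be bounded in terms of $c$.

\begin{lemma}\label{steinberg}
For terms $a$ and $a'$:
\begin{enumerate}
\item[(i)] $[E_{ij}(a),E_{kl}(a')]\approx1$ if $j\ne k$ and $i\ne l$;
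\item[(ii)] $[E_{ij}(a),E_{jk}(a')]\approx E_{ik}(aa')$ if $i\ne k$;
\item[(iii)] $E_{ij}(-a)\approx E_{ij}(a)^{-1}$, and $E_{ij}(2a)\approx E_{ij}(a)^2$ if $2a$ is a term.
\end{enumerate}
\end{lemma}

\begin{proof}
First, if (ii) holds for products of degree less than $d$, then (i) holds whenever $a$ and $a'$ each have degree less than $d$. For linear terms it takes at most $r^2$ relators \eqref{R1}. Otherwise use (ii) to split one of the two words through an index outside $\{i,j,k,l\}$, and induct on $\deg a+\deg a'$.

We now prove (ii) by induction on $d=\deg aa'$. Fix $i$ and $k$, and put $U_j(a,a')=[E_{ij}(a),E_{jk}(a')]$. We must show that, up to $\approx$, this depends only on $aa'$.

Let $d=2$. A relator \eqref{R2}, together with the four relators \eqref{R1} among its letters, presents the $5$-dimensional integral Heisenberg group. This group has quadratic Dehn function \cite{Allcock}. If $aa'=a_1a_1'$ and $j\ne l$, then $U_j(a,a')U_l(a_1,a_1')^{-1}$ is a word of length at most $8r$ that is trivial in such a group. So $U_j(a,a')\approx U_l(a_1,a_1')$. For $j=l$, pass through another index.

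Let $d\ge3$. Given a factorisation $aa'a''$ and distinct $i,j,l,k$, put $P=E_{ij}(a)$, $Q=E_{jl}(a')$ and $R=E_{lk}(a'')$. By induction,
$$P':=[P,Q]\approx E_{il}(aa'),\qquad Q':=[Q,R]\approx E_{jk}(a'a'').$$
Up to $\approx$, the word $P$ commutes with $R$, and $Q'$ commutes with $P'$ and $R$. Therefore
$${}^PQ'\approx[P'Q,R]={}^{P'}Q'\cdot[P',R]\approx[P',R]\,Q'.$$
This says that $U_j(a,a'a'')\approx U_l(aa',a'')$ whenever $j\ne l$.

Three middle indices are available. So for a factorisation $v_1\cdots v_d$ into linear terms, the word $U_j(v_1\cdots v_h,v_{h+1}\cdots v_d)$ is independent of $j$ and $h$, up to $\approx$. It is also unchanged when two adjacent factors are replaced by two with the same product, since we can put the cut elsewhere. A bounded number of such replacements brings any factorisation to a normal form: the $x$'s precede the $y$'s, the sign is on the first factor, and the powers of $2$ are as far left as possible. This proves (ii), and hence (i).

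Part (iii) is clear in degree $1$. Otherwise let $t=-1$ or $2$, and write $a=a_1a_2$ with $a_1$ and $ta_1$ linear terms. Now use (i), (ii) and the identity $[g^t,h]=[g,h]^t$, which holds when $g$ commutes with $[g,h]$.
\end{proof}

Call a term \emph{critical} if its monomial is one of
$$x^{2c+1},\qquad x^{c+1}y^{c-1},\qquad x^{2c-5}y^5.$$
Call a commutator $[E_{ij}(a),E_{jk}(a')]$ \emph{negligible} if $\bar a\in\fa$ and $\deg a'\ge c+1$. By Lemma~\ref{form}, conjugates of negligible commutators and of their inverses contribute zero to the sum in Lemma~\ref{charge}. Write $w\equiv w'$ if $w\approx w'$ holds after inserting $O(1)$ such conjugates.

If $a$ is critical and $v$ is any term, then
\begin{equation}\label{neg}
E_{ik}(av)\equiv1.
\end{equation}
Indeed, either $av$ has degree at least $2c+2$, or it has degree $2c+1$ and is divisible by $x^{c-1}y$, whose image is $\tau^qb_1\in\fa$. In both cases Lemma~\ref{steinberg}(ii) turns $E_{ik}(av)$ into a negligible commutator.

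When $aa'$ is critical, put $\langle a,a'\rangle_{ij}=[E_{ij}(a),E_{ji}(a')]$. Its inverse is $\langle a',a\rangle_{ji}$.

\begin{lemma}\label{symbols}
Whenever all the arguments are terms and the symbols are defined:
\begin{enumerate}
\item[(i)] $\langle aa',a''\rangle_{ik}\,\langle a'a'',a\rangle_{ji}\,\langle a''a,a'\rangle_{kj}\equiv1$ for distinct $i,j,k$;
\item[(ii)] $[\langle a,a'\rangle_{ij},E_{kl}(v)]\equiv1$ for all $k\ne l$ and all terms $v$;
\item[(iii)] $\langle2a,a'\rangle_{ij}\equiv\langle a,2a'\rangle_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $P=E_{ij}(a)$, $Q=E_{jk}(a')$ and $R=E_{ki}(a'')$ in the Hall--Witt identity
$$[[P,Q],{}^QR]\;[[Q,R],{}^RP]\;[[R,P],{}^PQ]=1.$$
We have $[P,Q]\approx E_{ik}(aa')$ and ${}^QR\approx E_{ji}(a'a'')R$. The word $E_{ji}(a'a'')$ commutes with $R$ up to $\approx$. By \eqref{neg} it commutes with $E_{ik}(aa')$ up to $\equiv$. So the first factor is $\equiv\langle aa',a''\rangle_{ik}$. The other two are treated by cyclic symmetry.

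(ii) If $\{k,l\}$ is disjoint from $\{i,j\}$, use Lemma~\ref{steinberg}(i). Next suppose $k\in\{i,j\}$ and $l\notin\{i,j\}$. Up to $\approx$, the words $E_{il}(\cdot)$ and $E_{jl}(\cdot)$ all commute, and conjugation by $E_{ij}(a)$ or $E_{ji}(a')$ acts on their arguments as the corresponding elementary $2\times2$ matrix. We may discard multiples of $aa'v$ by \eqref{neg}. The four conjugations that make up $\langle a,a'\rangle_{ij}$ then act as follows:
\begin{gather*}
(v,0)\mapsto(v,-a'v)\mapsto(v,-a'v)\mapsto(v,0)\mapsto(v,0),\\
(0,v)\mapsto(0,v)\mapsto(-av,v)\mapsto(-av,v)\mapsto(0,v).
\end{gather*}
The only cancellations are between a term and its negative, and Lemma~\ref{steinberg}(iii) covers these. The case $l\in\{i,j\}$, $k\notin\{i,j\}$ is the same, with rows in place of columns.

Finally suppose $\{k,l\}=\{i,j\}$. One of $a,a'$ has degree at least $2$. So (i) expresses $\langle a,a'\rangle_{ij}$ through two symbols that each share exactly one index with $\{k,l\}$, and the previous cases apply.

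(iii) By (ii) and Lemma~\ref{steinberg}(iii), both sides are $\equiv\langle a,a'\rangle_{ij}^2$.
\end{proof}

Let $\sigma(a,a')$ be the product of the $\langle a,a'\rangle_{ij}$ over the six ordered pairs of distinct $i,j\in\{1,2,3\}$. These words commute up to $\equiv$, so we write them additively. We have $\sigma(a,a')\equiv-\sigma(a',a)$. Summing Lemma~\ref{symbols}(i) over the permutations of $1,2,3$ gives the Leibniz rule
$$\sigma(aa',a'')\equiv\sigma(a,a'a'')+\sigma(a',aa'').$$
Hence, if $z=v_1\cdots v_d$ is a critical term written as a product of linear terms, and $1\le h<d$, then
\begin{equation}\label{leibniz}
\sigma(v_1\cdots v_h,\,v_{h+1}\cdots v_d)\equiv\sum_{i\le h}\sigma(v_i,z/v_i),
\qquad \sum_{i\le d}\sigma(v_i,z/v_i)\equiv0.
\end{equation}

We also allow one argument of $\sigma$ to be a difference of two terms, by setting $E_{ij}(a_1-a_2)=E_{ij}(a_1)E_{ij}(a_2)^{-1}$. By Lemma~\ref{symbols}(ii), $\sigma$ distributes over this difference, up to $\equiv$.

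Put $X=rx$, $Y=ry$ and $u_j=X^{c-j}Y^j$, and define
\begin{gather*}
\sigma_1=\sigma(u_1,\,u_4-u_{c-2}),\qquad \sigma_2=\sigma(u_2,\,u_3-u_{c-3}),\\
\sigma_3=\sigma(xX^{c-1}-Y^{c-1},\,X^{c+1}),\\
\Pi=2c(2c+1)\big((c^2-1)(\sigma_1-3\sigma_2)-2c(c-6)\sigma_3\big).
\end{gather*}
Here $\Pi$ is the corresponding product of powers of $\sigma_1,\sigma_2,\sigma_3$, in any fixed order.

\begin{prop}\label{identity}
The word $\Pi$ reduces to the empty word by $O(\ell)$ applications of $\equiv$.
\end{prop}

\begin{proof}
For a critical term $z=X^{i+i'}Y^{j+j'}$ of degree $2c$, put $\theta_z=\sigma(X,z/X)-\sigma(Y,z/Y)$. Take $2c$ times the first relation in \eqref{leibniz} and subtract $i+j$ times the second. This gives
$$2c\,\sigma(X^iY^j,X^{i'}Y^{j'})\equiv(ij'-ji')\,\theta_z.$$
Write $\theta$ and $\theta'$ for $\theta_z$ with $z=X^{c+1}Y^{c-1}$ and $z=X^{2c-5}Y^5$ respectively. Then
$$2c\,\sigma_1\equiv c\big(3\theta'-(c-3)\theta\big),\qquad 2c\,\sigma_2\equiv c\big(\theta'-(c-5)\theta\big),$$
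and so
\begin{equation}\label{first}
2c(\sigma_1-3\sigma_2)\equiv2c(c-6)\,\theta.
\end{equation}
The same formula gives $2c\,\sigma(Y^{c-1},X^{c+1})\equiv-(c^2-1)\theta$.

Now apply \eqref{leibniz} to $z=xX^{2c}$, and put $\chi=\sigma(X,xX^{2c-1})$. We obtain
$$\sigma(xX^{c-1},X^{c+1})\equiv-(c+1)\chi,\qquad \sigma(x,X^{2c})+2c\chi\equiv0.$$
By Lemma~\ref{symbols}(iii), consecutive words in the sequence $\sigma(2^hx,2^{-h}X^{2c})$, $0\le h\le\ell$, are related by $\equiv$. The sequence runs from $\sigma(x,X^{2c})$ to $\chi$. So $(2c+1)\chi$ reduces to the empty word in $O(\ell)$ steps. This is the only place where the number of steps is unbounded.

It follows that $2c(2c+1)\sigma_3$ reduces to $(2c+1)(c^2-1)\theta$ in $O(\ell)$ steps. Together with \eqref{first}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Proposition~\ref{identity}, the product of $\Pi$ with suitable conjugates of negligible commutators and their inverses equals, in $\Phi$, a product of $O(r^2\ell)$ conjugates of relators and their inverses.

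The arguments of $\sigma_1$ have images $r^c\tau^qb_1$ and $r^c\tau^qb_4$. Those of $\sigma_2$ have images $r^c\tau^qb_2$ and $r^c\tau^qb_3$. The first argument of $\sigma_3$ has image $0$, and the second has image in $\fm^{c+1}$. So each $\sigma_i$ is a product of six commutators of words that represent elements of $N$, and Lemma~\ref{charge} applies.

The negligible commutators and those in $\sigma_3$ contribute zero. Each commutator in $\sigma_1$, respectively $\sigma_2$, contributes
$$r^{2c}\Big(\frac{3}{2q+5}-\frac{c-3}{2q+c-1}\Big),\qquad\text{respectively}\qquad r^{2c}\Big(\frac{1}{2q+5}-\frac{c-5}{2q+c-1}\Big).$$
Since $2q+c-1=(2c+1)(c-1)$, the total is
$$2c(2c+1)(c^2-1)\cdot6\cdot\frac{2c-12}{2q+c-1}\,r^{2c}=24\,c(c+1)(c-6)\,r^{2c}.$$
Thus there is a constant $C$ such that $\FV^3_G(Cr^2\log r)\ge r^{2c}/C$ for every power $r\ge2$ of $2$. As $\FV^3_G$ is non-decreasing, we conclude that $\FV^3_\Gamma(n)\simeq\FV^3_G(n)\succeq(n/\log n)^c$.
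\end{proof}

\end{document}
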